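\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{cor}{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\begin{center}
{\Large\textbf{Transfer operators on lattice surfaces and the spectrum of moments for periodic polygonal billiards}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

{\small
\section*{Abstract}
Let $\mathcal T$ be a periodic polygonal billiard table whose unit cell unfolds to a lattice (Veech) surface, and assume that some periodic orbit of the cell escapes to infinity in $\mathcal T$. The wind-tree model with rational parameters and the right-angled zigzag channels of rational width are of this kind. For uniformly distributed initial position and direction, we prove that the $q$-th moment of the displacement at time $t$ is asymptotic to $C_qt^{\zeta(q)}$, with $C_q>0$, for every $q>0$. The function $\zeta$ is the critical exponent of a series over the affine group. It is strictly convex and piecewise analytic, its slope at $0$ is a Kontsevich--Zorich exponent, and it approaches the ballistic line $q-1$ exponentially fast without meeting it. Hence the piecewise linear ``biscaling'' law inferred from simulations of polygonal channels fails for all these tables. The proofs use transfer operators twisted by the monodromy, a renewal theorem in which aperiodicity comes from the cusps, and a closing argument for the positivity of $C_q$.

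\section*{Résumé}
Soit $\mathcal T$ un billard polygonal périodique dont la cellule se déplie en une surface de Veech et possède une orbite périodique qui part à l'infini dans $\mathcal T$. Pour une position et une direction initiales uniformes, nous montrons que le moment d'ordre $q>0$ du déplacement au temps $t$ est équivalent à $C_qt^{\zeta(q)}$, avec $C_q>0$. La fonction $\zeta$ est strictement convexe, analytique par morceaux, et s'approche de la droite balistique $q-1$ sans la rencontrer. La loi affine par morceaux déduite des simulations est donc fausse pour ces billards.
}

\medskip
\noindent\textbf{Key words and phrases:} polygonal billiards, anomalous diffusion, Veech surfaces, spectral gap, renewal theorem.

\section{Introduction, statement of results}

Let $\mathcal T\subset\R^2$ be a connected closed region with polygonal boundary. We assume that it is invariant under a discrete group $\Lambda$ of translations, of rank $1$ or $2$, and that the cell $\mathcal T/\Lambda$ is compact. A point particle moves in $\mathcal T$ at unit speed, with elastic reflections. Its initial position is uniform in the cell, its initial direction is independent and uniform on the circle, and $x_t$ denotes its position at time $t$. Transport in $\mathcal T$ is described by the \emph{spectrum of moments}
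\begin{equation}\label{spec}
q\longmapsto\lim_{t\to\infty}\frac{\log\mathbb E|x_t-x_0|^q}{\log t},\qquad q>0,
\end{equation}
provided that the limit exists. Among the shapes which this convex function may take, we distinguish four:
\begin{enumerate}
\item normal diffusion, where it equals $q/2$;
\item self-similar anomalous diffusion, where it equals $\xi q$ with $\xi\ne1/2$;
\item biscaling, where it equals $\xi q$ up to a critical order and then follows a ballistic line of slope $1$;
\item the strictly convex case, where each moment is carried by its own range of displacements.
\end{enumerate}
The last two are forms of strong anomalous diffusion in the sense of \cite{CMMV}.

Simulations show superdiffusion in tables with parallel walls. It has been attributed to \emph{propagating periodic orbits}, that is, regular trajectories which are periodic modulo $\Lambda$ but not in the plane \cite{SL}, \cite{SS}. The spectrum of such tables is commonly reported to be of type 3. This law is formulated in \cite[(1)]{CLM}, where it is illustrated on the right-angled zigzag channel. See also \cite{VGO}, where the lack of any theory for the exponents of polygonal channels is pointed out.

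The mathematical results on the growth of the displacement fix the direction first. By the work of Zorich \cite{Zo} and Forni \cite{Fo}, the growth in a typical direction is governed by a Lyapunov exponent of the Kontsevich--Zorich cocycle. For the periodic wind-tree model, Delecroix, Hubert and Lelièvre \cite{DHL} proved that the rate is $2/3$ in almost every direction, and Barazer \cite{Ba} obtained the same rate for time averages. Exceptional directions are studied in \cite{AAE} and \cite{CHLP}; by the latter, every rate in $[0,1)$ occurs when the parameters are rational. These results do not determine \eqref{spec}, because the average over directions is dominated by rare ones. To our knowledge the existence of the limit has not been proved for any of these tables, even for $q=2$. Here we determine the asymptotics of all moments for lattice tables with a propagating periodic orbit, and we show that they are always of type 4.

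We begin with translation surfaces. Let $X$ be a compact connected translation surface of area $1$, let $\Aff(X)$ be its group of orientation-preserving affine automorphisms, and let $D\gamma\in SL(2,\R)$ be the derivative of $\gamma\in\Aff(X)$. Given $c\in H^1(X;\R^m)$, we say that $(X,c)$ satisfies \emph{condition H} if:
\begin{itemize}
\item the group $D\Aff(X)$ is a lattice in $SL(2,\R)$;
\item $c$ has no drift, that is, $\int_Xc\wedge dx=\int_Xc\wedge dy=0$;
\item $c$ does not vanish on the core curve of some cylinder.
\end{itemize}
For $q>0$ we define $\zeta(q)$ as the abscissa of convergence, in the variable $s$, of
\begin{equation}\label{series}
\sum_{\gamma\in\Aff(X)}|\gamma^*c|^q\,\|D\gamma\|^{-2-s}.
\end{equation}
Consider the Zariski closure of the action of $\Aff(X)$ on $H^1(X;\R^m)$, and let $V$ be the span of the orbit of $c$ under its identity component. Let $\lambda$ be the top Lyapunov exponent of the Kontsevich--Zorich cocycle on $V$.

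\begin{thA}
Assume condition H. Then $\zeta$ is positive and strictly convex on $(0,\infty)$, and $\lim_{q\to0}\zeta(q)/q=\lambda$. There are $C>0$ and $\kappa\in(0,1)$ such that, for all $q>0$,
\[\max(\lambda q,\,q-1)<\zeta(q)<q,\qquad \zeta(q)\le q-1+C\kappa^q.\]
The function $\zeta$ is real analytic outside a discrete subset of $(0,\infty)$. If $V$ is irreducible, it is real analytic on $(0,\infty)$.
\end{thA}

We obtain $\zeta(q)$ from the dominant eigenvalue of a transfer operator acting on functions which are homogeneous of degree $q$ on $V$. The construction of its eigenfunctions and the convexity argument adapt those of Guivarc'h and Le Page \cite[Section 2]{GL} for independent random matrices; the lower bound on which they rest is also a form of Feng's quasi-multiplicativity \cite{Fe}. The cusps play a decisive role. A propagating cylinder makes the operator blow up at $s=q-1$, so that the critical value of $s$ stays strictly above the ballistic line.

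Let $\omega$ be a smooth closed form which represents $c$ and vanishes near the singularities. For a unit vector $\theta$, let $[p,p+t\theta]$ be the straight segment of length $t$ issued from $p\in X$ in the direction $\theta$. We write
\[\mathcal M_q(t)=\frac1{2\pi}\int_{\mathbb S^1}\int_X\Big|\int_{[p,p+t\theta]}\omega\,\Big|^q\,dp\,d\theta .\]

\begin{thB}
Assume condition H. For every $q>0$ there is $C_q\in(0,\infty)$ such that
\[\lim_{t\to\infty}t^{-\zeta(q)}\mathcal M_q(t)=C_q .\]
\end{thB}

No irreducibility or proximality is assumed here. We show that $\mathcal M_q$ satisfies a renewal equation up to an error of lower order, as in the implicit renewal theory of Kesten \cite{Ke} and Goldie \cite{Go}; for renewal theorems in symbolic dynamics see Lalley \cite{La}. The positivity of $C_q$ needs a separate geometric argument, which uses Zorich's device \cite{Zo} of closing a trajectory along a contracted direction.

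We return to billiards. Assume that the sides of $\mathcal T$ are not all parallel and that their linear reflections generate a finite group. The cell then unfolds to a translation surface $X$, and we call $\mathcal T$ a \emph{lattice table} if $D\Aff(X)$ is a lattice. This holds, for instance, when $\mathcal T$ is a union of tiles of the square or the equilateral triangular tiling \cite{GJ}. The differential of the position defines a class $c\in H^1(X;\R^2)$.

\begin{thC}
Let $\mathcal T$ be a lattice table with a propagating periodic orbit. Then $(X,c)$ satisfies condition H, and for every $q>0$
\[\mathbb E|x_t-x_0|^q\sim C_q\,t^{\zeta(q)}\qquad(t\to\infty),\qquad 0<C_q<\infty .\]
Thus the spectrum \eqref{spec} exists and has the properties listed in Theorem A. In particular it is affine on no interval. The same holds for one coordinate of $x_t-x_0$, provided that some periodic orbit propagates in this coordinate.
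\end{thC}

\begin{cor}
The biscaling law fails in the following two families.
\begin{enumerate}
\item Theorem C applies to the zigzag channel $\{(x,y):0\le y-\dist(x,2\mathbb Z)\le b\}$ for every rational $b>0$. The case $b=1$ is the channel of \cite[Fig.~2]{CLM}.
\item Theorem C applies to the wind-tree model with $\mathbb Z^2$-periodic obstacles of size $a\times b$, for all rational $a,b\in(0,1)$ and for all the other lattice parameters. The spectrum of each coordinate is real analytic on $(0,\infty)$ and has slope $2/3$ at $0$.
\end{enumerate}
\end{cor}

The exponentially small distance from $\zeta(q)$ to $q-1$ is consistent with the numerical observation of a ballistic branch. We have no closed formula for $\zeta(q)$, and we prove nothing about tables which are not lattice tables.

Theorem A is proved in Sections 2 and 3. Section 4 contains the renewal theorem. Theorems B and C and the Corollary are proved in Section 5.

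\section{Transfer operators attached to a lattice surface}

In this section we code directions by products of positive matrices, and we construct eigenfunctions for the corresponding operators. Condition H is assumed from now on; it forces the genus to be at least $2$. The letter $C$ denotes positive constants which may depend on $X$, $c$ and the exponents, but not on words or points. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$.

\subsection{Notation and preliminary results}

The cup product and the scalar product of $\R^m$ give a symplectic form $\langle\cdot,\cdot\rangle$ on $H^1(X;\R^m)$. We use the following known facts.

\begin{itemize}
\item[(F1)] (Veech \cite{Ve}.) The map $\Aff(X)\to PSL(2,\R)$ has finite kernel, and its image is not cocompact. The directions of cylinders are exactly the parabolic fixed points. If $D\gamma$ is parabolic, some power $\pi$ of $\gamma$ is a \emph{multitwist}: a product of Dehn twists, all of the same sign, about the cores $g_j$ of all the cylinders in the fixed direction. Then $\pi^*=I+N$ with $N^2=0$, and
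\begin{equation}\label{twist}
\langle Nv,v\rangle=\pm\sum_jm_j|v(g_j)|^2,\qquad m_j>0 .
\end{equation}
\item[(F2)] (Deligne \cite[4.2.6]{De}; see \cite{Mo}.) Finite index subgroups of $\Aff(X)$ act completely reducibly on $H^1(X;\R)$.
\item[(F3)] (Forni \cite[Section 2]{Fo}.) Along the Teichmüller flow $\mathrm{diag}(e^t,e^{-t})$, the logarithmic derivative of the Hodge norm of a class without drift is bounded, in absolute value, by a continuous function of the surface which is everywhere less than $1$.
\end{itemize}

We fix a free subgroup $\Gamma\subset\Aff(X)$ of finite index which injects in $PSL(2,\R)$ and whose action on cohomology has connected Zariski closure. Then $V$ is spanned by the $\Gamma$-orbit of $c$, and its elements have no drift. By (F2), $V=\bigoplus_iW_i$ with $W_i$ irreducible. Since $c$ generates $V$, all its components are nonzero.

The following coding is a variant of the cutting sequences of Series \cite{Se}; see \cite{AD} for a related model. We identify the boundary of the hyperbolic plane $\mathbb H^2$ with the set $\mathbb P^1$ of directions. Choose an ideal triangulation of $\Gamma\backslash\mathbb H^2$ and lift it to $\mathbb H^2$. An \emph{edge} $e$ will mean an edge of the lifted triangulation together with one of its two sides. We denote by $J(e)\subset\mathbb P^1$ the closed arc on that side, and by $\bar e$ the same geodesic with the other side.

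The triangle adjacent to $e$ on the chosen side has two further edges $eL$ and $eR$, which we take facing away from it. Thus $J(e)=J(eL)\cup J(eR)$. As in the Farey triangulation, $L$ and $R$ are bijections of the set of edges and generate a transitive group. They commute with $\Gamma$.

The group $\Gamma$ acts freely on the edges, with finitely many orbits. We fix a set $E$ of representatives which contains a pair $e_0,\bar e_0$, and we call its elements \emph{states}. Let $Q=\R_+^2$. For $e\in E$ we choose $B_e\in SL(2,\R)$ such that $B_eQ$ projects onto $J(e)$.

A \emph{block} is one of the maps $L^nR$, $R^nL$ with $n\ge1$, read from left to right. As $a$ runs over the blocks, the arcs $J(ea)$ have disjoint interiors and their union is the interior of $J(e)$. A \emph{word} $u$ of length $|u|=n$ consists of an initial state $e$ and a sequence of $n$ blocks. We write $eu=\gamma_ue'$ with $\gamma_u\in\Gamma$ and $e'\in E$. We call $e'$ the final state of $u$, and we call $u$ a \emph{loop} if $e'=e$. We set
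\[A_u=\pm B_e^{-1}\,D\gamma_u\,B_{e'},\qquad \rho_u=\gamma_u^*|_V ,\]
the sign being such that $A_u$ has nonnegative entries. For concatenated words, $A_{uu'}=A_uA_{u'}$ and $\rho_{uu'}=\rho_{u'}\rho_u$.

\begin{lemm}\label{coding}
\begin{enumerate}
\item The words of length one fall into finitely many sequences $(a_j)_{j\ge0}$. In each sequence the initial and final states are constant, and
\[A_{a_j}=(I+jU)A_{a_0},\qquad \rho_{a_j}=\rho_{a_0}(I+jN).\]
Here $A_{a_0}$ has positive entries, $U\neq0$ is nonnegative and nilpotent, and $I+N$ is the action of a multitwist. Hence $\|A_{a_j}\|\asymp1+j$ and $\|\rho_a\|\le C\|A_a\|$. For at least one sequence, $N\ne0$ on $V$.
\item There is $K_0$ such that, in any nonempty product $A$ of the matrices $A_a$, the two entries of each row have ratio at most $K_0$. Hence $|Az|\asymp\|A\||z|$ on $Q$, and $\|A_{uu'}\|\asymp\|A_u\|\|A_{u'}\|$. The cone $A_uQ$ has angle $\asymp\|A_u\|^{-2}$, and $\sum_{|u|=n}\|A_u\|^{-2}\asymp1$.
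\item There is $\vartheta>1$ such that $\|A_u\|\ge C^{-1}\vartheta^{|u|}$.
\item Any two states are joined by a word. The $\gamma_u$, for $u$ a loop at a given state, generate the group $\Gamma$.
\item There is $\kappa\in(0,1)$ such that $\|\rho_u\|\le C\kappa^{|u|}\|A_u\|$.
\end{enumerate}
\end{lemm}

\begin{proof}
1. Choose $n_*$ such that $L^{n_*}$ and $R^{n_*}$ preserve every $\Gamma$-orbit. Then $eL^{n_*}=\pi e$, where $\pi\in\Gamma$ fixes an endpoint of $J(e)$ and is parabolic. After replacing $n_*$ by a multiple, all such $\pi$ are multitwists with unipotent derivative. For $1\le n\le n_*$ take $a_j=L^{n+jn_*}R$, so that $ea_j=\pi^jea_0$, and proceed in the same way with $R$. This gives the formulae. The matrix $A_{a_0}$ is positive because $J(ea_0)$ lies in the interior of $J(e)$.

The direction of a cylinder on which $c$ does not vanish is a vertex of the triangulation. It is therefore the image by some $\gamma\in\Gamma$ of the fixed direction of one of these multitwists. By \eqref{twist}, $N\gamma^*c\ne0$.

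2. Each row of $A$ is a nonnegative combination of the rows of one of the finitely many positive matrices $A_{a_0}$. The other assertions follow, since $\det A_u=1$ and the cones of the words of length $n$ issued from a given state tile $Q$ up to a null set.

3. Distinct words issued from $e$ give distinct edges $eu$. By discreteness, $\|A_u\|\to\infty$ uniformly as $|u|\to\infty$. The almost multiplicativity in 2 makes this growth exponential.

4. We have $L=(L^2R)(LR)^{-1}$, and similarly for $R$. So the blocks generate a transitive group on the edges. On the finite set of orbits, the inverse of a block is one of its powers, which gives the first assertion.

Let $\Gamma'$ be the group generated by the loops at $e$, and choose for each state $e'$ a word $r(e')$ from $e'$ to $e$. If $a$ leads from $e'$ to $e''$ and $u$ leads from $e$ to $e'$, then
\[\gamma_{r(e')}^{-1}\gamma_a\gamma_{r(e'')}=\gamma_{ur(e')}^{-1}\gamma_{uar(e'')}\in\Gamma'.\]
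Hence the $\Gamma$-equivariant map $\gamma e'\mapsto\gamma\gamma_{r(e')}\Gamma'$ is invariant under all blocks. It is therefore constant, and $\Gamma'=\Gamma$.

5. Let $o\in\mathbb H^2$ be the point of the Teichmüller disc which represents $X$. The Teichmüller distance from $o$ to $\gamma o$ is $\log\|D\gamma\|$. Let $o_j=\gamma_{u_j}o$, where $u_j$ is the prefix of length $j$ of $u$, and let $n=|u|$. By 2, every $o_j$ lies within a bounded distance of the geodesic $[o,o_n]$. By 3, the distance from $o_i$ to $o_j$ is at least $|i-j|\log\vartheta-C$. So this geodesic, whose length is $\log\|A_u\|+O(1)$, spends a time at least $n/C-C$ over a fixed compact part of $\Gamma\backslash\mathbb H^2$. We conclude by (F3).
\end{proof}

Almost every direction in $J(e)$ is coded by an infinite word. The corresponding points $o_n$ lie within a bounded distance of the geodesic ray towards this direction. Hence, by Oseledets' theorem, the prefixes $u_n$ of this word satisfy
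\begin{equation}\label{lyap}
\log\|\rho_{u_n}\|\big/\log\|A_{u_n}\|\longrightarrow\lambda\qquad\text{almost everywhere.}
\end{equation}

Let $W_*$ be one of the summands $W_i$ on which some $N$ is nonzero. By \eqref{twist}, the symplectic form does not vanish on $W_*$. By irreducibility it is nondegenerate there. Hence $\|\rho_u|_{W_*}\|\ge1$ for every word $u$.

\subsection{Eigenfunctions}

On positive functions on $Q\setminus\{0\}$ which are homogeneous of degree $1$, we use the distance $\dist(\ell,\ell')=\sup|\log(\ell/\ell')|$. Composition with $A_u$ does not increase it.

Let $\mathcal L_0$ be the set of positive linear forms whose two coefficients have ratio at most $K_0$. Let $\mathcal L$ be the smallest closed set which contains $\mathcal L_0$ and the functions $z\mapsto|B_ez|$, and which is stable under positive multiples and under composition with the $A_a$. By Lemma \ref{coding}(2), we have $\ell(z)\asymp\ell(1,1)|z|$ uniformly on $\mathcal L$, and the elements with $\ell(1,1)=1$ are equi-Lipschitz. These elements therefore form a compact set.

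Let $W$ be a finite dimensional space with a right linear action of $\Gamma$; we still write $\rho_u$ for the action of $\gamma_u$. We consider points $y=(e,v,\ell)\in E\times(W\setminus\{0\})\times\mathcal L$. For a word $u$ from $e$ to $e'$ and for $r>0$, we write
\[yu=(e',\rho_uv,\ell\circ A_u),\qquad y_r=(e,v,\ell/r),\qquad \tau(y)=1/\ell(1,1).\]
Thus $\tau(y_r)=r\tau(y)$ and $\tau(yu)\asymp\tau(y)/\|A_u\|$. The transfer operator is
\[P\Phi(y)=\sum_a\Phi(ya),\]
where the sum runs over the blocks issued from $e$. We say that $\Phi$ has \emph{type} $(q,s)$ if $\Phi(e,xv,\ell/r)=|x|^qr^{2+s}\Phi(e,v,\ell)$ for all $x\ne0$ and $r>0$. An example is $g_{q,s}(y)=|v|^q\tau(y)^{2+s}$. Finally we put
\[w(u)=\|\rho_u\|^q\|A_u\|^{-2-s},\qquad Z_n=\sum_{|u|=n}w(u).\]
We have $Z_{n+n'}\le CZ_nZ_{n'}$. So, if $Z_1<\infty$, the limit $k_W(q,s)=\lim Z_n^{1/n}$ exists and $Z_n\ge C^{-1}k_W(q,s)^n$.

\begin{prop}\label{eigen}
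Assume that $W$ is irreducible, $q>0$ and $Z_1<\infty$, and write $k=k_W(q,s)$. Then
\begin{equation}\label{Zn}
Z_n\le Ck^n(1+k+\dots+k^{m_0}),
\end{equation}
where $C$ and $m_0$ can be taken independent of $s$ in a bounded set. There is a continuous function $h\asymp g_{q,s}$ of type $(q,s)$ such that $Ph=kh$. In particular $P^ng_{q,s}\asymp k^ng_{q,s}$.
\end{prop}

The proof uses the following lemma.

\begin{lemm}\label{steer}
If $W$ is irreducible, there is a finite set $\mathcal U$ of words with the following property. For any states $e,e'$, any $v\in W$ and any endomorphism $B$ of $W$, some $u\in\mathcal U$ from $e$ to $e'$ satisfies $|B\rho_uv|\ge C^{-1}\|B\||v|$.
\end{lemm}

\begin{proof}
A subspace which is invariant under the loops at $e$ is $\Gamma$-invariant, by Lemma \ref{coding}(4). So for $v\neq0$ the vectors $\rho_uv$, with $u$ from $e$ to $e'$, span $W$. For each pair $(B,v)$ with $\|B\|=|v|=1$, some $B\rho_uv$ is therefore nonzero. These pairs form a compact set, and the lemma follows.
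\end{proof}

\begin{proof}[Proof of Proposition \ref{eigen}]
Write $g=g_{q,s}$, and let $m_0$ be the maximal length in $\mathcal U$. Applying Lemma \ref{steer} to $B=\rho_{u'}$, for each word $u'$ of length $n$, we get
\begin{equation}\label{window}
P^ng\le CZ_n\,g,\qquad \sum_{j=0}^{m_0}P^{n+j}g\ge C^{-1}Z_n\,g .
\end{equation}
We let $P$ act on the continuous functions of type $(q,s)$, with the norm $\sup|\Phi|/g$. The first inequality shows that its spectral radius is at most $k$. Iterating the second one shows that the spectral radius of $\sum_{j\le m_0}P^{n+j}$ is at least $C^{-1}Z_n$. This gives \eqref{Zn}. Hence $k>0$ and $Z_n\asymp k^n$.

For unit vectors $v,v'$ we have
\[\big||\rho_uv|^q-|\rho_uv'|^q\big|\le C\|\rho_u\|^q|v-v'|^{\min(1,q)}.\]
Also $\dist(\ell\circ A_u,\ell'\circ A_u)\le\dist(\ell,\ell')$. So the functions $k^{-n}P^ng$ are uniformly bounded and uniformly Hölder on the compact set $\{|v|=\tau=1\}$. A subsequence of their Cesàro means converges uniformly to a function $h$ with $Ph=kh$. By \eqref{window}, $h\asymp g$.
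\end{proof}

\section{Convexity of the spectrum and spectral gaps}

Here we express $\zeta$ through the operator $P$ and we prove Theorem A. By Lemma \ref{coding}(1), $Z_1$ is finite on $V$ when $s>q-1$. On this domain we write $k=k_V=\max_ik_{W_i}$.

\subsection{The equation $k(q,s)=1$}

\begin{prop}\label{root}
For $q>0$ we have $q-1<\zeta(q)<q$, and $\zeta(q)$ is the unique solution $s>q-1$ of $k(q,s)=1$. The function $\zeta$ is convex.
\end{prop}

\begin{proof}
By Hölder's inequality each $\log k_{W_i}$ is convex in $(q,s)$, hence continuous. Lemma \ref{coding}(3) gives
\begin{equation}\label{decr}
k_{W_i}(q,s+\varepsilon)\le\vartheta^{-\varepsilon}k_{W_i}(q,s)\qquad(\varepsilon>0).
\end{equation}
Parts 2 and 5 of the same lemma give $k(q,q)\le\kappa^q<1$. On $W_*$ we have $Z_1\ge C^{-1}\sum_{j\ge1}j^{q-2-s}$, which tends to infinity as $s$ decreases to $q-1$. By \eqref{Zn}, so does $k(q,s)$. Hence the equation has a unique solution $s(q)\in(q-1,q)$. The function $s(q)$ is convex because the set $\{k\le1\}$ is convex.

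It remains to identify $s(q)$ with the abscissa of \eqref{series}, in which we may replace $\Aff(X)$ by $\Gamma$. All components of $c$ are nonzero, so Proposition \ref{eigen} gives, for the words issued from a given state,
\[\sum_{|u|=n}|\rho_uc|^q\|A_u\|^{-2-s}\asymp k(q,s)^n .\]
The map $u\mapsto\gamma_u$ has bounded multiplicity, so \eqref{series} diverges at $s=s(q)$.

Conversely, let $\gamma\in\Gamma$. One of the edges $\gamma e_0$, $\gamma\bar e_0$ has the form $euL^n$ or $euR^n$, with $e\in\{e_0,\bar e_0\}$ and $n\ge0$. Hence $\gamma=\gamma_u\pi^j\gamma'$, where $\pi$ is a multitwist of Lemma \ref{coding}(1) at the final state of $u$, $j\ge0$, and $\gamma'$ belongs to a finite set. Then $\|D\gamma\|\asymp(1+j)\|A_u\|$ and $|\gamma^*c|\le C(1+j)|\rho_uc|$. So \eqref{series} converges for $s>s(q)$.
\end{proof}

\subsection{Strict convexity}

\begin{prop}\label{convex}
The function $\zeta$ is positive and strictly convex.
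\end{prop}

We first examine the case of equality in the Cauchy--Schwarz inequality.

\begin{lemm}\label{rigid}
Let $W$ be one of the $W_i$. Let $(q_1,s_1)$ and $(q_2,s_2)$ satisfy $q_j>0$, $s_j>q_j-1$ and $q_1\ne q_2$, and let $(q_0,s_0)$ be their midpoint. Assume that $k_W\le1$ at the first two points and $k_W=1$ at the midpoint. Then the operators $\rho_u|_W$ are uniformly bounded.
\end{lemm}

\begin{proof}
Let $h_0,h_1,h_2$ be the corresponding eigenfunctions, and let $f=\sqrt{h_1h_2}$. This function has type $(q_0,s_0)$, so $f/h_0$ attains its minimum $\mu>0$ at some point $y=(e,v,\ell)$. For every $n$,
\[f(y)=\mu P^nh_0(y)\le P^nf(y)\le\sqrt{P^nh_1(y)\,P^nh_2(y)}\le f(y).\]
All these inequalities are therefore equalities. It follows that $h_1(yu)/h_2(yu)=h_1(y)/h_2(y)$ for every word $u$ issued from $e$. This gives $|\rho_uv|\asymp\|A_u\|^\beta$, with $\beta=(s_2-s_1)/(q_2-q_1)$.

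By Lemma \ref{steer}, we then have $\|\rho_u|_W\|\asymp\|A_u\|^\beta$ for all words. Along a sequence $(a_j)$, the norm $\|\rho_{a_j}|_W\|$ is comparable either to $1$ or to $j$. Hence $\beta$ is $0$ or $1$, and Lemma \ref{coding}(5) excludes $\beta=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
Suppose that $\zeta(q)\le0$. Then $q<1$ and $k(q,0)\le1$. Since $\|\rho_u|_{W_*}\|\ge1$, we get for $0<q'\le q$
\[1\le k_{W_*}(q',0)\le k_{W_*}(q,0)\le1 .\]
Lemma \ref{rigid} shows that the $\rho_u$ are bounded on $W_*$, contrary to the choice of $W_*$. So $\zeta>0$.

Suppose now that $\zeta$ is affine on an interval with midpoint $q_0$. Choose a summand $W$ with $k_W(q_0,\zeta(q_0))=1$. By Lemma \ref{rigid} the $\rho_u$ are bounded on $W$. Then $k_W(q_0,\zeta(q_0))\le\vartheta^{-\zeta(q_0)}<1$, a contradiction.
\end{proof}

\subsection{Small and large moments}

For $\ell\in\mathcal L$, let $\sigma_\ell$ be the measure $|z\wedge dz|$ on the curve $\{z\in Q:\ell(z)=1\}$. In polar coordinates it is $\ell(\theta)^{-2}d\theta$, so its mass $|\sigma_\ell|$ is comparable to $\ell(1,1)^{-2}$. Since $\det A_a=1$, we have
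\begin{equation}\label{sigma}
\sigma_\ell=\sum_a(A_a)_*\,\sigma_{\ell\circ A_a}.
\end{equation}

\begin{prop}\label{ends}
We have $\lim_{q\to0}\zeta(q)/q=\lambda$, and $\zeta(q)\le q-1+C\kappa^q$ with $C$ independent of $q$.
\end{prop}

\begin{proof}
For $y=(e,v,\ell)$, let $\mathbb E_y$ be the expectation for the direction drawn according to $\sigma_\ell/|\sigma_\ell|$. Let $u_n$ be the first $n$ blocks of its coding. These laws have uniformly bounded densities. By \eqref{sigma}, given the earlier blocks, the next block $a$ has probability at most $C\|A_a\|^{-2}$.

For $\beta\in\R$ put $\xi_n=\log\|\rho_{u_n}\|-\beta\log\|A_{u_n}\|$. We have $|\xi_n|\le C\log\|A_{u_n}\|+C$. Hence $\xi_n/n$ is bounded in $L^2$, and for fixed $n$ the variable $|\xi_n|$ has an exponential moment, uniformly in $y$. By \eqref{lyap} and Lemma \ref{coding}(3), it follows that $\mathbb E_y\xi_n\to-\infty$ if $\beta>\lambda$ and $\mathbb E_y\xi_n\to+\infty$ if $\beta<\lambda$, uniformly in $y$.

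Let $\beta>\lambda$. The function $f(y)=|v|^q\tau(y)^{\beta q}|\sigma_\ell|$ is comparable to $g_{q,\beta q}$. It satisfies
\[P^nf(y)\le f(y)\,\mathbb E_ye^{q(\xi_n+C)},\]
with $C$ independent of $n$ and $q$. We fix $n$ large and then take $q$ small. This gives $P^nf\le f$, hence $k(q,\beta q)\le1$ and $\zeta(q)\le\beta q$.

Let $\beta<\lambda$, and let $q$ be so small that $\beta q>q-1$. Jensen's inequality gives $Z_n\ge C^{-1}\mathbb E_ye^{q\xi_n}\ge C^{-1}$ for $s=\beta q$ and large $n$. Hence $\zeta(q)\ge\beta q$. This proves the first assertion.

Finally let $s=q-1+\varepsilon$ with $0<\varepsilon\le1$. By parts 1, 2 and 5 of Lemma \ref{coding},
\[Z_n\le C_q'\,\kappa^{qn}\sum_{|u|=n}\|A_u\|^{-1-\varepsilon}\le C_q'\,\kappa^{qn}(C/\varepsilon)^n,\]
where $C$ depends neither on $q$ nor on $\varepsilon$. So $k(q,s)\le C\kappa^q/\varepsilon$. We take $\varepsilon=C\kappa^q$ if this number is at most $1$; otherwise the bound follows from $\zeta(q)<q$.
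\end{proof}

\subsection{Spectral gap and analyticity}

\begin{prop}\label{analytic}
Each function $k_{W_i}$ is real analytic on $\{q>0,\ s>q-1\}$.
\end{prop}

We first reduce to the proximal case. Fix a state $e$. The loops at $e$ form a semigroup which has the same Zariski closure as $\Gamma$. This closure is connected, so the semigroup is strongly irreducible on $W_i$.

By \cite[Lemmas 4.1 and 4.36]{BQ}, there are an integer $p\ge1$ and a subquotient $W$ of $\wedge^pW_i$ with the following properties. The semigroup acts strongly irreducibly on $W$, one of its elements is proximal on $W$, and $\|\rho_u|_W\|\asymp\|\rho_u|_{W_i}\|^p$ for loops $u$ at $e$. The group $\Gamma$ acts on $W$ by Lemma \ref{coding}(4). The comparison of norms extends to all words, since a word can be completed to such a loop by a prefix and a suffix taken from a finite set. Hence $k_{W_i}(q,s)=k_W(q/p,s)$.

In the rest of this subsection we work on $W$, at a point $(q,s)$ with $s>pq-1$, and we write $k=k_W(q,s)$. We fix $0<\varepsilon<\min(1,q/2)$ and put
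\[\psi(u)=\|\rho_u\|^{q-2\varepsilon}\,\|{\wedge^2}\rho_u\|^{\varepsilon}\,\|A_u\|^{-2-s}.\]
Then $\psi\le w$ and $\psi(uu')\le C\psi(u)\psi(u')$. The next lemma plays the part which the simplicity of the top Lyapunov exponent plays in \cite[Section 3]{GL}.

\begin{lemm}\label{gap}
We have $\liminf_{n\to\infty}k^{-n}\sum_{|u|=n}\psi(u)=0$.
\end{lemm}

\begin{proof}
Let $\eta>0$ and $M\ge1$. A large power $u_0$ of a proximal loop satisfies $\psi(u_0)\le\eta\,w(u_0)$. Put $\varpi=k^{-|u_0|}w(u_0)$, so that $\varpi\le C$. No constant below depends on $u_0$.

Consider the Markov chain which, starting from $y$, reads the word $u$ with probability $k^{-|u|}h(yu)/h(y)$. By Lemma \ref{steer}, from any $y$ it reads a word $uu_0$ with $u\in\mathcal U$ with probability at least $\varpi/C$.

Let $n_1=\lceil M/\varpi\rceil$ and $n=n_1(m_0+|u_0|)$. Cut the words of length $n$ into $n_1$ stretches of equal length. Call a word \emph{good} if $u_0$, with its initial state, begins at one of the first $m_0+1$ places of some stretch. The chain reads a word which is not good with probability at most $(1-\varpi/C)^{n_1}\le e^{-M/C}$. Summing over the states and over $v$ in an orthonormal basis, we find that such words have total $w$-weight at most $Ce^{-M/C}k^n$.

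The words containing $u_0$ at one given place have total $\psi$-weight at most $C\eta\varpi k^n$, by \eqref{Zn}. There are $(m_0+1)n_1$ places to consider. Therefore
\[k^{-n}\sum_{|u|=n}\psi(u)\le Ce^{-M/C}+C(M+1)\eta .\]
We choose $M$ large and then $\eta$ small. Since $|u_0|$ can be taken arbitrarily large, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{analytic}]
The set $\mathcal L_0$ is stable under composition with the $A_a$. Functions of type $(q,s)$ on $E\times(W\setminus\{0\})\times\mathcal L_0$ correspond to functions on the compact space $Y=E\times\mathbb P(W)\times\mathbb P(\mathcal L_0)$. On them $P$ acts by
\[P_{q,s}\phi(y)=\sum_a|\rho_av|^q\,\tau(ya)^{2+s}\,\phi(ya)\qquad(|v|=\tau(y)=1).\]
We give $\mathbb P(W)$ the distance $\delta(v,v')=|v\wedge v'|/(|v||v'|)$, and $\mathbb P(\mathcal L_0)$ the Hilbert distance. By Birkhoff's contraction theorem and Lemma \ref{coding}(2), each $A_a$ contracts the latter by a fixed factor $\chi<1$.

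If $v,v'$ are unit vectors with $|\rho_uv'|\le|\rho_uv|$, then
\[|\rho_uv'|^q\,\delta(\rho_uv,\rho_uv')^\varepsilon\le\|\rho_u\|^{q-2\varepsilon}\|{\wedge^2}\rho_u\|^\varepsilon\,\delta(v,v')^\varepsilon .\]
Also, the weight of the word $u$ in $P_{q,s}^n$ has $\varepsilon$-Hölder norm at most $Cw(u)$. Hence the Hölder seminorm $[\cdot]_\varepsilon$ satisfies
\[[P_{q,s}^n\phi]_\varepsilon\le Ck^n\sup|\phi|+C\Big(\chi^{n\varepsilon}k^n+\sum_{|u|=n}\psi(u)\Big)[\phi]_\varepsilon .\]
By Lemma \ref{gap}, the coefficient of $[\phi]_\varepsilon$ is less than $k^n$ for some $n$. By Hennion's theorem \cite{He}, this Doeblin--Fortet inequality implies that the essential spectral radius of $P_{q,s}$ on $C^\varepsilon(Y)$ is less than $k$. The function $h$ of Proposition \ref{eigen} is Hölder by construction, so $k$ is an isolated eigenvalue of finite multiplicity. It has no Jordan block, since $k^{-n}P_{q,s}^n$ is bounded in the uniform norm.

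Let $\phi$ be a real eigenfunction for $k$. The set where $\phi/h$ is maximal is stable under $y\mapsto yu$, and so is the set where it is minimal. Hence these sets contain points $y=(e,v,\ell)$ and $y'=(e,v',\ell')$ respectively. Let $u_0$ be a proximal loop at $e$. The Zariski closure of the loops is connected and acts irreducibly. So some loop $u$ sends both $v$ and $v'$ outside the repelling hyperplane of $\rho_{u_0}$. The distance in $Y$ between $yuu_0^n$ and $y'uu_0^n$ then tends to $0$. Thus $\phi/h$ is constant, and $k$ is a simple eigenvalue.

The estimates above hold for each single block and for complex parameters near $(q,s)$. They show that the series defining $P_{q,s}$ converges normally in the operator norm of $C^\varepsilon(Y)$, so it is holomorphic. By perturbation theory, the eigenvalue near $k$ is unique and depends analytically on the parameters. For real parameters it coincides with $k_W$, because $k_W$ is an eigenvalue and is continuous.
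\end{proof}

\begin{proof}[Proof of Theorem A]
Positivity, strict convexity and the behaviour at $0$ and $\infty$ are given by Propositions \ref{root}, \ref{convex} and \ref{ends}. The inequality $\zeta(q)>\lambda q$ follows from strict convexity and the value of the slope at $0$.

Fix $q_0>0$ and consider the indices $i$ with $k_{W_i}(q_0,\zeta(q_0))=1$. By Proposition \ref{analytic}, \eqref{decr} and the implicit function theorem, each equation $k_{W_i}(q,s)=1$ has an analytic solution $s=\zeta_i(q)$ near $q_0$. There $\zeta$ is the maximum of these finitely many functions. This gives the last two assertions.
\end{proof}

\section{A renewal theorem for the transfer operator}

In this section we study functions which are almost invariant under $P$ at large scales. We fix $q>0$, we work on $W=V$, and we write $\zeta=\zeta(q)$ and $g=g_{q,\zeta}$. Uniform continuity refers to the distance $|v-v'|+\dist(\ell,\ell')$ on the set $\{|v|=1\}$.

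\begin{theo}\label{renewal}
Let $F$ be homogeneous of degree $q$ in $v$. Assume that $F/g$ is bounded and uniformly continuous, and that $|F-PF|\le C\tau^{-\delta}g$ on $\{\tau\ge1\}$ for some $\delta>0$. Then there is a function $H$ of type $(q,\zeta)$ such that $(F-H)/g$ tends uniformly to $0$ as $\tau\to\infty$.
\end{theo}

The proof rests on an estimate for first passages and on a property of Choquet--Deny type.

\subsection{First passages}

Let $h_i$ be the eigenfunction of type $(q,\zeta)$ on $W_i$, extended by $0$ at $v=0$. We put
\[h(e,v,\ell)=\sum_ih_i(e,v_i,\ell),\]
where the $v_i$ are the components of $v$. Then $h\asymp g$, the quotient $h/g$ is uniformly continuous, and $Ph\le h$. One of the terms, which we denote by $h^*$, satisfies $Ph^*=h^*$.

For $\tau(y)>T$, let $\mathcal S_T(y)$ be the set of words $u$ such that $\tau(yu)\le T$, while $\tau(yu')>T$ for all proper prefixes $u'$ of $u$. Let $\mathcal P_T(y)$ be the set of these prefixes, the empty word included. By Lemma \ref{coding}(3), all these words have bounded length for given $y$ and $T$. We write $\delta_0=\zeta-q+1>0$.

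\begin{lemm}\label{stop}
Let $\tau(y)>T$.
\begin{enumerate}
\item We have $\sum_{u\in\mathcal S_T(y)}h(yu)\le h(y)$. For $K\ge1$, the words with $\tau(yu)\le T/K$ contribute at most $CK^{-\delta_0}h(y)$ to this sum.
\item Assume that $|\Phi|\le Cg_{q,s}$ for some $s>q-1$, and that $|\Phi-P\Phi|\le C'\tau^{-\delta}h$ on $\{\tau>T\}$, with $\delta>0$. Then
\[\Big|\Phi(y)-\sum_{u\in\mathcal S_T(y)}\Phi(yu)\Big|\le C_\delta\,C'\,T^{-\delta}h(y).\]
\end{enumerate}
\end{lemm}

\begin{proof}
Since $Ph\le h$, we have $\sum h(yu)\le h(y)$ over any set of words none of which is a prefix of another. This gives the first inequality.

We also have $\tau(yuu')\le C\vartheta^{-|u'|}\tau(yu)$. So the words with $\tau(yu)\in(2^jT,2^{j+1}T]$ form a union of a bounded number of such sets. Summing over $j\ge0$, we get for $\delta>0$
\begin{equation}\label{occup}
\sum_{u\in\mathcal P_T(y)}\tau(yu)^{-\delta}h(yu)\le C_\delta T^{-\delta}h(y).
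\end{equation}
Part 2 follows from \eqref{occup} and the identity
\[\Phi(y)=\sum_{u\in\mathcal S_T(y)}\Phi(yu)+\sum_{u\in\mathcal P_T(y)}(\Phi-P\Phi)(yu),\]
in which the series converge absolutely.

Finally, if $u=u'a$ and $\tau(yu)\le T/K$, then $\|A_a\|\ge C^{-1}K\tau(yu')/T$. By Lemma \ref{coding}(1), for all $y'$ and $x>0$,
\[\sum_{\|A_a\|\ge x}h(y'a)\le C\,h(y')\sum_{\|A_a\|\ge x}\|A_a\|^{q-2-\zeta}\le Cx^{-\delta_0}h(y').\]
We apply this to $y'=yu'$ and sum over $u'$, using \eqref{occup} with $\delta=\delta_0$.
\end{proof}

\subsection{Harmonic functions are homogeneous}

The next proof follows the classical maximum argument of \cite[XI.2]{Fel}. Aperiodicity comes from the fact that $\log\|A_{a_j}\|$ tends to infinity with increments tending to $0$.

\begin{lemm}\label{CD}
Let $\Psi$ be bounded, uniformly continuous and homogeneous of degree $0$ in $v$. If $P(\Psi h)=\Psi h$, then $\Psi(y_r)=\Psi(y)$ for all $y$ and all $r>0$.
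\end{lemm}

\begin{proof}
Fix $r$, and put $\Delta(y)=\Psi(y_r)-\Psi(y)$ and $\mu=\sup\Delta$. Suppose that $\mu>0$. The hypotheses are preserved by the dilations $\Psi\mapsto\Psi(\,\cdot\,_{r'})$, and by locally uniform limits of such dilates. By Ascoli's theorem we may therefore assume that $\Delta(y)=\mu$ at some point $y=(e,v,\ell)$.

The operator $P$ commutes with dilations, so $P(\Delta h)=\Delta h$. Thus
\[\mu h(y)=\sum_a\Delta(ya)h(ya)\le\mu Ph(y)\le\mu h(y).\]
It follows that $\Delta(ya)=\mu$ for every block $a$.

Take a sequence $(a_j)$ from $e$ to some $e'$, as in Lemma \ref{coding}(1). The normalized vectors $\rho_{a_0}(v+jNv)$ converge to a unit vector $v_\infty$. The function $\ell_\infty=\ell\circ(UA_{a_0})$ is positive on $Q\setminus\{0\}$, and $\dist(\ell\circ A_{a_j},j\ell_\infty)\to0$. Since $\log(j+1)-\log j\to0$, uniform continuity gives
\[\Delta(e',v_\infty,x\ell_\infty)\longrightarrow\mu\qquad\text{as the real number }x\to\infty .\]
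For each $J$, the sum $\sum_{i<J}\Delta(e',v_\infty,xr^{-i}\ell_\infty)$ telescopes, so it is at most $2\sup|\Psi|$. Letting $x\to\infty$, we get $J\mu\le2\sup|\Psi|$ for all $J$, which is absurd. So $\Delta\le0$. The same argument applies to $-\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{renewal}]
By Ascoli's theorem there is a sequence $T_n\to\infty$ such that $(F/h)(y_{T_n})$ converges locally uniformly to a bounded, uniformly continuous function $\Psi(y)$. By dominated convergence and the hypothesis on $F-PF$, the function $H=\Psi h$ satisfies $PH=H$. By Lemma \ref{CD}, it has type $(q,\zeta)$.

Fix $K\ge1$. It follows that $|F-H|\le\varepsilon_nh$ on $\{T_n/K\le\tau\le T_n\}$, with $\varepsilon_n\to0$. We apply Lemma \ref{stop} to $\Phi=F-H$ and $T=T_n$. For all $y$ with $\tau(y)>T_n$, this gives
\[|F-H|(y)\le\big(CT_n^{-\delta}+\varepsilon_n+CK^{-\delta_0}\big)h(y).\]
Since $K$ and $n$ are arbitrary, the theorem follows.
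\end{proof}

\section{The moments of the displacement}

We now show that the moments satisfy the hypotheses of Theorem \ref{renewal} and that their limit is positive. We keep the notation of Section 4, and we write $\bar q=\max(1,q)$.

\subsection{Notation and main result}

For $v\in V$, choose a smooth closed form $\omega_v$ which represents $v$, vanishes near the singularities, and depends linearly on $v$. We may assume that $\omega_c=\omega$. For $z\in\R^2$ and almost every $p\in X$, we put
\[S(v,z,p)=\int_{[p,p+z]}\omega_v,\qquad M(v,z)=\int_X|S(v,z,p)|^q\,dp .\]
We have $|S(v,z,p)|\le C|v||z|$. Translation flows preserve the area, so $M(v,-z)=M(v,z)$. For the same reason, $M^{1/\bar q}$ is subadditive in $z$ along each line through $0$. It is also subadditive in $v$.

For $0\le x\le1$, write $xz=(r+x)z-rz$ and average over $r\in[1,2]$. This gives
\begin{equation}\label{average}
M(v,xz)\le C\int_1^3M(v,rz)\,dr\qquad(|x|\le1).
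\end{equation}

For $y=(e,v,\ell)$ we define
\[F(y)=\int M(v,B_ez)\,d\sigma_\ell(z)=\int_{Q\cap\mathbb S^1}M\Big(v,\frac{B_e\theta}{\ell(\theta)}\Big)\frac{d\theta}{\ell(\theta)^2}.\]
Then $0\le F\le Cg_{q,q}$. The arcs $J(e_0)$ and $J(\bar e_0)$ tile $\mathbb P^1$, so
\begin{equation}\label{MF}
\mathcal M_q(t)=\frac1{\pi t^2}\sum_{e\in\{e_0,\bar e_0\}}F\big(e,c,|B_e\cdot|/t\big).
\end{equation}

\begin{prop}\label{hyp}
The function $F$ satisfies the hypotheses of Theorem \ref{renewal}.
\end{prop}

The proof is given in the next subsection, after two lemmas.

\subsection{An approximate renewal equation}

\begin{lemm}\label{onestep}
If $0\le s\le q$ and $s>q-1$, then $\big|F^{1/\bar q}-(PF)^{1/\bar q}\big|^{\bar q}\le C_s\,g_{q,s}$.
\end{lemm}

\begin{proof}
Let $a$ be a block from $e$ to $e'$, and let $\gamma=\gamma_a$. The form $\gamma^*\omega_v-\omega_{\rho_av}$ is exact, and its uniform norm is at most $C\|A_a\||v|$. Since $X$ has finite diameter, the functions
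\[f_1(a,z,p)=S(v,D\gamma\,B_{e'}z,\gamma p),\qquad f_2(a,z,p)=S(\rho_av,B_{e'}z,p)\]
differ by at most $C\|A_a\||v|$.

Write $\tau=\tau(y)$. On the curve $\{\ell\circ A_a=1\}$ we have $|z|\asymp\tau/\|A_a\|$, so $|f_1|$ and $|f_2|$ are both at most $C|v|\tau$ there. Hence
\[|f_1-f_2|\le C|v|\min(\|A_a\|,\tau)\le C|v|\,\|A_a\|^{1-s/q}\tau^{s/q}.\]

We integrate with respect to $\sigma_{\ell\circ A_a}(dz)\,dp$ and sum over $a$. The map $\gamma$ preserves the area, so by \eqref{sigma} the integral of $|f_1|^q$ is $F(y)$. That of $|f_2|^q$ is $PF(y)$. Since $|\sigma_{\ell\circ A_a}|\asymp\tau^2\|A_a\|^{-2}$, that of $|f_1-f_2|^q$ is at most
\[C|v|^q\tau^{2+s}\sum_a\|A_a\|^{q-s-2}\le C_s\,g_{q,s}(y).\]
We conclude by the triangle inequality in $L^q$.
\end{proof}

\begin{lemm}\label{bound}
There is $\delta>0$ such that $|F-PF|\le C\tau^{-\delta}g$. Moreover $F\le Cg$.
\end{lemm}

\begin{proof}
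Let $\zeta<s_+<q$, and choose $\eta>0$ with $(1+\eta)k(q,s_+)<1$. Lemma \ref{onestep} gives $F\le(1+\eta)PF+Cg_{q,s_+}$. We iterate this inequality, using Proposition \ref{eigen} on each summand. The remainder tends to $0$, since
\[P^nF\le Ck(q,q)^ng_{q,q}\qquad\text{and}\qquad k(q,q)\le k(q,s_+).\]
We obtain $F\le Cg_{q,s_+}$, and hence also $PF\le Cg_{q,s_+}$.

By Propositions \ref{root} and \ref{convex}, we can fix $s_-$ with $\max(0,q-1)<s_-<\zeta$. Lemma \ref{onestep}, with $s=s_-$, gives
\[|F-PF|\le\bar q\,\max(F,PF)^{1-1/\bar q}\,\big|F^{1/\bar q}-(PF)^{1/\bar q}\big|\le Cg_{q,s'},\]
where $s'=(1-1/\bar q)s_++s_-/\bar q$. If $s_+$ is close enough to $\zeta$, then $s'<\zeta$. This proves the first assertion.

On $\{\tau\le1\}$ we have $F\le Cg_{q,q}\le Cg$. Lemma \ref{stop} with $T=1$ extends this bound to $\{\tau>1\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hyp}]
In view of Lemma \ref{bound}, only the uniform continuity of $F/g$ remains. By subadditivity in $v$,
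\[\big|F(e,v,\ell)^{1/\bar q}-F(e,v',\ell)^{1/\bar q}\big|^{\bar q}\le F(e,v-v',\ell)\le C|v-v'|^q\tau^{2+\zeta}.\]

Now let $y=(e,v,\ell)$ and $y'=(e,v,\ell')$, with $\dist(\ell,\ell')\le\eta\le1$. In the integral defining $F(y')$, replacing the weight $\ell'(\theta)^{-2}$ by $\ell(\theta)^{-2}$ changes the value by a factor between $e^{-2\eta}$ and $e^{2\eta}$. Moreover
\[\frac{\theta}{\ell'(\theta)}-\frac{\theta}{\ell(\theta)}=x(\theta)\,\frac{2\eta\,\theta}{\ell(\theta)},\qquad|x(\theta)|\le1 .\]
We use subadditivity along lines, the triangle inequality and \eqref{average}. They show that the $\bar q$-th root of the modified integral differs from $F(y)^{1/\bar q}$ by at most the $\bar q$-th root of
\[C\int_1^3(2\eta r)^{-2}F(y_{2\eta r})\,dr\le C\eta^\zeta g(y).\]
Since $\zeta>0$, the proposition follows.
\end{proof}

\subsection{Closed loops and positivity of the limit}

\begin{prop}\label{positive}
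For all large $t$ we have $\int_{|z|\le t}M(c,z)\,dz\ge C^{-1}t^{2+\zeta}$.
\end{prop}

The link between the monodromy and actual trajectories is the following lemma.

\begin{lemm}\label{closing}
For every word $u$ issued from $e_0$,
\[|\rho_uc|^q\le C+C\int_{\Delta_u}M(c,z)\,dz,\qquad \Delta_u=\{z\in B_{e_0}A_uQ:\ |z|\le C\|A_u\|\}.\]
\end{lemm}

\begin{proof}
Let $\gamma=\gamma_u$, and let $e'$ be the final state of $u$. We may assume that $\|A_u\|$ is large, since otherwise $|\rho_uc|$ is bounded. Let $w_0$ be a unit vector with $|D\gamma\,w_0|\le1$. By Lemma \ref{coding}(2), $|D\gamma\,z|\asymp\|D\gamma\||z|$ on the cone $B_{e'}Q$. So the line $\R w_0$ makes an angle at least $\varphi_0$ with this cone, where $\varphi_0>0$ does not depend on $u$.

Fix an embedded flat disc $\mathcal D\subset X$, and a concentric open disc $\mathcal D'$ whose radius is smaller by a large factor depending on $\varphi_0$. Fix a direction $\theta_0$ in the interior of $B_{e'}Q$ which carries no saddle connection. The first return trajectories in this direction to a suitable transversal segment in $\mathcal D'$, closed along the segment, form a spanning family of $H_1(X;\R)$; see \cite{Yo}.

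We thus obtain finitely many classes $g_j$ which span $H_1(X;\R)$, lengths $l_j$, nonempty open sets $O_j\subset\mathcal D'$, and an arc $\Theta\subset B_{e'}Q$ of unit vectors around $\theta_0$, with the following property. For $p\in O_j$ and $\theta\in\Theta$, the segment $[p,p+l_j\theta]$ avoids the singularities and ends at a point $p'\in\mathcal D'$, and the loop obtained by closing it in $\mathcal D'$ has class $g_j$. These data depend only on $e'$.

In the chart of $\mathcal D$, the vector $p'-p$ is $l_j\theta$ minus the holonomy of $g_j$. It does not depend on $p$. By the angle condition and the choice of $\mathcal D'$, we can lengthen or shorten the segment inside $\mathcal D$, to a bounded length $l=l(j,\theta,u)$, so that its endpoint is joined to $p$ by a segment of $\mathcal D$ parallel to $w_0$. The image by $\gamma$ of this closing segment has bounded length. Integrating $\omega_c$ along the image of the loop, we get
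\[\big|S(c,l\,D\gamma\,\theta,\gamma p)-(\rho_uc)(g_j)\big|\le C .\]

We integrate over $p\in O_j$ and use \eqref{average}. With a constant $l_0\ge|l|$, this gives
\[|(\rho_uc)(g_j)|^q\le C+C\int_1^3M(c,r\,l_0\,D\gamma\,\theta)\,dr .\]
Now we integrate over $\theta\in\Theta$ and sum over $j$. The map $D\gamma$ preserves the area and sends $B_{e'}Q$ onto $\pm B_{e_0}A_uQ$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
Let $y=(e_0,c,\ell)$ with $\tau(y)=t$ large. All components of $c$ are nonzero, so $h^*(y)\asymp h(y)\asymp t^{2+\zeta}$. Since $Ph^*=h^*$, Lemma \ref{stop}(2) gives $h^*(y)=\sum_{u\in\mathcal S_1(y)}h^*(yu)$.

Let $\mathcal S'$ be the set of $u\in\mathcal S_1(y)$ with $\tau(yu)>1/K$. By Lemma \ref{stop}(1), for a fixed large $K$ these words carry at least half of the sum. For them $h^*(yu)\le C|\rho_uc|^q$, so
\[t^{2+\zeta}\le C\sum_{u\in\mathcal S'}|\rho_uc|^q .\]

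For $u\in\mathcal S'$ we have $\|A_u\|\le Ct$, and the cones $A_uQ$ have disjoint interiors. By Lemma \ref{coding}(2), there are at most $Ct^2$ such words. Lemma \ref{closing} now gives
\[t^{2+\zeta}\le Ct^2+C\int_{|z|\le Ct}M(c,z)\,dz .\]
Since $\zeta>0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{hyp}, Theorem \ref{renewal} and \eqref{MF}, the quantity $t^{-\zeta}\mathcal M_q(t)$ converges to a finite limit $C_q\ge0$. We have
\[\int_{|z|\le t}M(c,z)\,dz=2\pi\int_0^tr\,\mathcal M_q(r)\,dr .\]
If $C_q$ were $0$, this would be $o(t^{2+\zeta})$, contrary to Proposition \ref{positive}.
\end{proof}

\subsection{Periodic billiards}

\begin{proof}[Proof of Theorem C]
Let $G$ be the finite group generated by the linear reflections in the sides. The surface $X$ is made of copies of the cell indexed by $G$. The uniform measure on $X\times\mathbb S^1$ projects to our initial distribution.

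On the copy indexed by $\sigma\in G$, the differential of the position is the constant form $\sigma^{-1}dz$. These forms fit together into a bounded closed form on $X$, of class $c$. The sides are not all parallel, so $G$ contains a nontrivial rotation and $\sum_{\sigma\in G}\sigma^{-1}=0$. Hence $c$ has no drift. A propagating periodic orbit lifts to a closed regular geodesic of $X$ on which $c$ does not vanish. So condition H holds. It also holds for any coordinate of $c$ which does not vanish on such a geodesic.

Finally, $x_t-x_0$ differs from $\int_{[p,p+t\theta]}\omega$ by a bounded quantity, and $\zeta(q)>0$. The result therefore follows from Theorems A and B; rescaling $X$ to area $1$ only changes the constant $C_q$.
\end{proof}

\begin{proof}[Proof of the Corollary]
1. After a rotation by $\pi/4$ and a dilation, the channel is a union of unit squares of the integer grid. It is therefore a lattice table.

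Start from a generic point $(0,y_0)$ with velocity $(1,0)$. In the strip $0<x<1$ both walls have slope $1$, so the velocity alternates between $(1,0)$ and $(0,1)$. The particle thus reaches the line $x=1$ with velocity $(1,0)$. The channel is symmetric about this line, so the particle arrives at $(2,y_0)$ with velocity $(1,0)$. This is a propagating periodic orbit.

2. For rational parameters, a dilate of the table is a union of unit squares. For all parameters, the horizontal and vertical corridors carry propagating periodic orbits. So Theorem C applies to the displacement and to each of its coordinates.

By \cite{DHL}, each coordinate of $c$ lies in a two-dimensional subspace of $H^1(X;\R)$ which is invariant under a finite index subgroup of $\Aff(X)$, and on which the top exponent is $2/3$. The corresponding space $V$ lies in this subspace and contains the irreducible symplectic space $W_*$. Hence $V=W_*$ is the whole subspace. Thus $V$ is irreducible and $\lambda=2/3$, and we apply Theorem A.
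\end{proof}

\end{document}
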